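\documentclass[reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\usepackage{hyperref}
\usepackage{parskip}

\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Rem}[Theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Unit}{\mathbf{1}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\msH}{\mathscr{H}}
\newcommand{\msK}{\mathscr{K}}
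\newcommand{\msN}{\mathscr{N}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\Har}{\mathrm{Har}}

\title{Drinfeld doubles of higher rank quantum groups and a normal subgroup theorem for tensor C$^*$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a compact connected simple Lie group of rank at least two, and let $0<q<1$. We show that a dimension-preserving unitary tensor functor on $\Rep K_q$ is either fully faithful or takes its values in a fusion category. This is a counterpart of the normal subgroup theorem of Margulis, in which the Drinfeld double of $K_q$ replaces the ambient Lie group. We also prove character rigidity for the compact quantum groups of Kac type which are monoidally equivalent to an adjoint $K_q$. As an application, the quantum automorphism group of the Higman--Sims graph has no infinite proper quantum subgroups, and its Haar state is its only factorial trace of type $\mathrm{II}_1$.
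\end{abstract}

\section*{Introduction}

A unitary tensor C$^*$-category behaves in many respects like a discrete group. In particular it has a unitary representation theory, which can be set up by means of multipliers \cite{PV15}, half-braidings \cite{NY16a} or the tube algebra \cite{GJ16,PSV18}. For the representation category of a compact quantum group, these all describe representations of the Drinfeld double \cite{DCFY14,NY18}. De Commer and Konings \cite{DCK22} constructed the Drinfeld double for the partial compact quantum groups of \cite{DCT15}, which realize arbitrary unitary tensor C$^*$-categories, with a view towards applications to those categories. This raises the question of how much of the structure of a category is controlled by its double.

A central test case is the category $\Rep K_q$, where $K$ is a compact connected simple Lie group and $0<q<1$. Its double quantizes the complexification of $K$, and the category shares several features with a lattice in that complex group. It has property (T) when the rank is at least two \cite{Ara17}, its adjoint part has the Howe--Moore property \cite{ALW18}, and its Poisson boundary is the quantum flag manifold \cite{Izu02,INT06,Tom07,NY16b}. For lattices, such properties are the starting point of a much stronger rigidity theory. By the normal subgroup theorem of Margulis \cite{Mar91}, every quotient of a higher rank lattice by a non-central normal subgroup is finite. This was extended to measure preserving actions by Stuck and Zimmer \cite{SZ94}, and to traces by Bekka \cite{Bek07}, Peterson \cite{Pet14} and Boutonnet and Houdayer \cite{BH21}. We know of no earlier result of this kind for tensor categories or quantum groups which do not come from groups.

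The role of a quotient map is played by a unitary tensor functor which preserves intrinsic dimensions. Such a functor is always faithful, and passing to a quotient means adding morphisms. Our main result, Theorem \ref{TheoNST}, is that \emph{if $K$ has rank at least two, then every dimension-preserving unitary tensor functor on $\Rep K_q$ is either fully faithful or takes its values in a fusion category}. For all but countably many $q$ only the first alternative occurs. In terms of subfactors, a planar algebra which properly contains the planar algebra of an irreducible representation of $K_q$ must have finite depth. This is in sharp contrast with rank one, where one obtains the Temperley--Lieb--Jones planar algebra, which is contained in every subfactor planar algebra of the same index.

Our second result, Theorem \ref{TheoChar}, is character rigidity: \emph{if $K$ has rank at least two and trivial center, and $\G$ is of Kac type and monoidally equivalent to $K_q$, then every factorial trace on $\mcO(\G)$ is either finite-dimensional or the Haar state}. It applies to the quantum automorphism group of the Higman--Sims graph.

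The division of the proofs into an amenability half and a property (T) half is due to Margulis. The idea of using mixing along a singular direction to find a flag manifold inside a boundary comes from Nevo and Zimmer \cite{NZ99}, and the use of harmonic operators in the study of traces comes from Peterson \cite{Pet14}. These arguments move points of a flag manifold by elements of a split torus, and neither is available here. We replace them by an explicit contraction in the C$^*$-algebra of $K_q$ (Proposition \ref{PropWall}) and by a faithfulness property of the boundary (Proposition \ref{PropFaithful}).

The paper has three parts.

In the \emph{first section}, we describe unitary representations of a tensor C$^*$-category in a form suited to our purposes, and we extend the Howe--Moore theorem for $\Rep K_q$ from spherical to arbitrary matrix coefficients.

In the \emph{second section}, we study harmonic families with values in a unitary representation. We show that their translates along a wall of the Weyl chamber converge to elements of the Poisson boundary, and that in higher rank the limits can be made non-trivial.

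In the \emph{third section}, we prove the normal subgroup theorem and character rigidity, and we apply both to the Higman--Sims graph.

\section{Unitary representations of tensor C$^*$-categories}

\subsection{Unitary representations}

A \emph{unitary tensor C$^*$-category} $\mcC$ is a rigid tensor C$^*$-category with irreducible unit $\Unit$, closed under finite direct sums and subobjects. We take it to be strict, and we refer to \cite{NT13} for the general theory. We write $\mcC(X,Y)$ for the morphisms from $X$ to $Y$, and $d$ for the intrinsic dimension. Standard solutions $R_Z: \Unit\to \bar Z\otimes Z$ and $\bar R_Z:\Unit \to Z\otimes \bar Z$ of the conjugate equations give the trace $\Tr$ and the partial traces
\begin{equation}\label{EqPartTr}
(\Tr_Z\otimes \id)(s) = (R_Z^*\otimes 1)(1_{\bar Z}\otimes s)(R_Z\otimes 1),\qquad (\id\otimes \Tr_Z)(s) = (1\otimes \bar R_Z^*)(s\otimes 1_{\bar Z})(1\otimes \bar R_Z).
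\end{equation}
We put $\tr_Z = d(Z)^{-1}\Tr_Z$. Inner products are linear in the second variable.

If $Z$ is irreducible, then by Frobenius reciprocity any non-zero subobject of $X\otimes Z$ or $Z\otimes X$ has dimension at least $d(Z)/d(X)$. Hence
\begin{equation}\label{EqNormTr}
\|a\| \leq \frac{d(X)}{d(Z)}\Tr(a)\qquad \textrm{for positive } a \textrm{ in } \End(X\otimes Z)\textrm{ or }\End(Z\otimes X).
\end{equation}

\begin{Def}\label{DefRep}
A \emph{unitary representation} $\msH$ of $\mcC$ consists of Hilbert spaces $\msH(X,Y)$ for $X,Y\in \mcC$, together with linear operations which send $\xi \in \msH(X,Y)$ to
\[
s\xi t\in \msH(X',Y'),\qquad 1_Z\otimes \xi\in \msH(Z\otimes X,Z\otimes Y),\qquad \xi\otimes 1_Z\in \msH(X\otimes Z,Y\otimes Z)
\]
for $s\in \mcC(Y,Y')$, $t\in \mcC(X',X)$ and $Z\in \mcC$, such that the following conditions hold.
\begin{enumerate}
\item The operations satisfy the identities of a strict linear tensor category (linearity, associativity, unitality, functoriality and the interchange law), with $\xi$ in the place of one of the morphisms.
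\item With the partial traces defined by \eqref{EqPartTr}, we have
\[
\langle s\xi t,\eta\rangle = \langle \xi,s^*\eta t^*\rangle,\qquad \langle 1_Z\otimes \xi,\eta\rangle = \langle \xi,(\Tr_Z\otimes \id)\eta\rangle,\qquad \langle \xi\otimes 1_Z,\eta\rangle = \langle \xi,(\id\otimes \Tr_Z)\eta\rangle.
\]
\end{enumerate}
We call $\xi\in \msH(\Unit,\Unit)$ \emph{invariant} if $1_Z\otimes \xi = \xi\otimes 1_Z$ for all $Z$.
\end{Def}

It follows that $\|s\xi t\|\leq \|s\|\|\xi\|\|t\|$ and $\|1_Z\otimes \xi\|^2 = \|\xi\otimes 1_Z\|^2 = d(Z)\|\xi\|^2$. The orthogonal complement of a subrepresentation is again a subrepresentation. The \emph{trivial} representation is $\mcC$ itself, with $\langle s,t\rangle = \Tr(s^*t)$.

\begin{Def}
A unitary tensor functor $F:\mcC\to \mcD$ between unitary tensor C$^*$-categories is \emph{dimension-preserving} if $d(FX) = d(X)$ for all $X$. It is \emph{dominant} if each object of $\mcD$ is a subobject of some $FX$.
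\end{Def}

A dimension-preserving functor sends standard solutions to standard solutions. So any unitary representation of $\mcD$ restricts along $F$ to one of $\mcC$. In particular we obtain the unitary representation
\[
\msH_F(X,Y) = \mcD(FX,FY).
\]
It contains the trivial representation, and we write $\msH_F^{\circ}$ for the complement. Then $\msH_F^{\circ}(\Unit,\Unit)=0$, so $\msH_F^{\circ}$ has no non-zero invariant vectors. For $A\neq \Unit$ irreducible we have $\msH_F^{\circ}(\Unit,A) = \mcD(\Unit,FA)$.

Let $\msH$ be any unitary representation. For each $V\in \Irr(\mcC)$, choose an orthogonal basis of $\msH(\Unit,V)$ consisting of vectors of norm $d(V)^{1/2}$. We write the union of these bases as $(b_i)_i$, with $b_i\in \msH(\Unit,V_i)$.

\begin{Lem}\label{LemExp}
Each $\xi\in \msH(X,Y)$ has unique expansions
\[
\xi = \sum_i s_i(1_X\otimes b_i) = \sum_i t_i(b_i\otimes 1_X),\qquad s_i\in \mcC(X\otimes V_i,Y),\quad t_i\in \mcC(V_i\otimes X,Y).
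\]
The terms in each expansion are mutually orthogonal, and $\|\xi\|^2 = \sum_i \Tr(s_i^*s_i) = \sum_i \Tr(t_i^*t_i)$.
\end{Lem}
\begin{proof}
By irreducibility of the $V_i$, we have
\[
\langle s(1_X\otimes b_i),s'(1_X\otimes b_j)\rangle = \langle b_i,(\Tr_X\otimes \id)(s^*s')b_j\rangle = \delta_{ij}\Tr(s^*s').
\]
Further $\xi = (\bar R_X^*\otimes 1)(1_X\otimes \xi')$ with $\xi' = (1_{\bar X}\otimes \xi)R_X \in \msH(\Unit,\bar X\otimes Y)$. Decomposing $\bar X\otimes Y$ into irreducibles, we see that the vectors $s(1_X\otimes b_i)$ are total. The second expansion is obtained in the same way.
\end{proof}

Consider the ind-object $\sfH = \oplus_i V_i$, in the sense of \cite{NY16a}. The lemma identifies $\msH(Z,Y)$ unitarily with both $\Hom(Z\otimes \sfH,Y)$ and $\Hom(\sfH\otimes Z,Y)$, naturally in $Y$ and $Z$. Hence there are natural unitaries $c_Z: Z\otimes \sfH\to \sfH\otimes Z$ whose matrix entries $c_Z^{ji}\in \mcC(Z\otimes V_i,V_j\otimes Z)$ satisfy
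\begin{equation}\label{EqHalfBr}
b_j\otimes 1_Z = \sum_i c_Z^{ji}(1_Z\otimes b_i).
\end{equation}
Applying \eqref{EqHalfBr} twice gives $c_{Z\otimes Z'} = (c_Z\otimes 1)(1\otimes c_{Z'})$, so $c$ is a unitary half-braiding. Conversely, a unitary half-braiding on an ind-object $\sfH$ makes the spaces $\Hom(X\otimes \sfH,Y)$ into a unitary representation.

\begin{Rem}
Definition \ref{DefRep} is thus a reformulation of the notion of a $*$-representation of the tube algebra \cite{GJ16,PSV18}. For the representation category of a compact quantum group it describes the unitary Yetter--Drinfeld modules, that is, the $*$-representations of the Drinfeld double \cite{NY18}. For Yetter--Drinfeld modules over partial compact quantum groups, see \cite[Section 3.3]{DCK22}.
\end{Rem}

The action of the double is given by the operators
\begin{equation}\label{EqTheta}
\Theta_u: \msH(\Unit,X)\to \msH(\Unit,Y),\qquad \Theta_u(b) = (\id\otimes \tr_Z)\big(u(1_Z\otimes b)\big),\qquad u\in \mcC(Z\otimes X,Y\otimes Z).
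\end{equation}
They satisfy
\begin{equation}\label{EqThetaCoef}
\langle b',\Theta_u(b)\rangle = d(Z)^{-1}\langle b'\otimes 1_Z,u(1_Z\otimes b)\rangle,\qquad \|\Theta_u\|\leq \|u\|.
\end{equation}
For $X=Y=\Unit$ and $u=1_Z$ we write $\vartheta_Z = \Theta_u$. The operators $d(Z)\vartheta_Z$ form a $*$-representation of the fusion algebra on $\msH(\Unit,\Unit)$. By \cite[Section 4]{NY16a}, the functions $Z\mapsto \langle \xi,\vartheta_Z\xi\rangle$ on $\Irr(\mcC)$ are completely positive multipliers in the sense of \cite{PV15}.

\subsection{The category $\Rep K_q$}\label{SecKq}

From here until the end of Section \ref{SecHarm}, we fix a compact connected simple Lie group $K$ \emph{with trivial center and of rank at least two}, a maximal torus $T$ and a number $0<q<1$, and we put $\mcC = \Rep K_q$.

We follow the conventions of \cite[Chapter 2]{NT13}. An object $X$ is a Hilbert space $H_X$ with a unitary corepresentation $U_X\in B(H_X)\otimes \mcO(K_q)$, and $U_{X\otimes Y} = U_{X,13}U_{Y,23}$. Its matrix coefficients are
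\[
u_{\xi,\eta} = (\langle \xi|\otimes 1)U_X(|\eta\rangle\otimes 1).
\]
We let $W$ be the direct sum of $\Unit$ and the adjoint representation. It is self-conjugate and generates $\mcC$. We will use the following standard facts.
\begin{itemize}
\item The algebra $\mcO(K_q)$ has no zero divisors \cite[Chapter 9]{Jos95}.
\item The quantum group $K_q$ is coamenable, so the universal C$^*$-completion $C(K_q)$ embeds in $L^{\infty}(K_q)$, and the Haar state $h$ is faithful on it \cite[Section 2.7]{NT13}.
\item The maximal quantum subgroup of Kac type is $T$ \cite{Tom07}. So every finite-dimensional $*$-representation of $\mcO(K_q)$ is a direct sum of evaluations at points of $T$.
\item We have $\dim H_X<d(X)$ unless $X$ is a multiple of $\Unit$.
\end{itemize}

We also need two deeper results. The first is property (T), proved by Arano \cite{Ara17} (see \cite[Section 5]{PV15} for the passage to the adjoint group). The second is the Howe--Moore property, proved by Arano, de Laat and Wahl \cite{ALW18}.

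\begin{Theorem}\label{TheoKnown}
Let $\msH$ be a unitary representation of $\mcC$.
\begin{enumerate}
\item If there are unit vectors $\xi_n\in \msH(\Unit,\Unit)$ with $\|1_W\otimes \xi_n-\xi_n\otimes 1_W\|\to 0$, then $\msH$ has a non-zero invariant vector.
\item For each $\xi\in \msH(\Unit,\Unit)$, the function $Z\mapsto \langle \xi,\vartheta_Z\xi\rangle$ on $\Irr(\mcC)$ has a limit at infinity.
\end{enumerate}
\end{Theorem}

Note that
\begin{equation}\label{EqAlmInv}
\|1_W\otimes \xi-\xi\otimes 1_W\|^2 = 2d(W)\langle \xi,(1-\vartheta_W)\xi\rangle.
\end{equation}
As $W$ is a generator, the invariant vectors are exactly the fixed vectors of $\vartheta_W$.

\subsection{Decay of matrix coefficients}

\begin{Lem}\label{LemFinHalf}
Let $c$ be a unitary half-braiding on an object $X$ of $\mcC$. Then $X$ is a multiple of $\Unit$, and $c$ is the identity.
\end{Lem}
\begin{proof}
Composing $c_Z$ with the flip gives unitaries in $B(H_Z)\otimes B(H_X)$ which are natural and multiplicative in $Z$. They are therefore the images of the $U_Z$ under a $*$-representation of $\mcO(K_q)$ on $H_X$. So there are finitely many $t\in T$ and projections $p_t\in B(H_X)$ with sum $1$ such that
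\[
c_Z(z\otimes e) = \sum_t p_te\otimes tz.
\]
Let $z\in H_Z$ be a highest weight vector of regular weight $\lambda$, and consider the unitary $w = \sum_t t^{\lambda}p_t$. For a simple root $\alpha$, the generator $F_{\alpha}$ of $U_q(\mathfrak{g})$ has coproduct $F_{\alpha}\otimes K_{\alpha}^{-1}+1\otimes F_{\alpha}$. Comparing the components along $z$ in the identity $c_ZF_{\alpha}(z\otimes e) = F_{\alpha}c_Z(z\otimes e)$, we find
\[
wF_{\alpha} = q^{-(\lambda,\alpha)}F_{\alpha}w\qquad \textrm{on }H_X.
\]
Taking norms gives $F_{\alpha}=0$ on $H_X$. As this holds for all $\alpha$, the object $X$ is a multiple of $\Unit$. Then each $t$ with $p_t\neq 0$ acts by an intertwiner in every $Z$. So $t$ is central in $K$, and $t=1$.
\end{proof}

For $b\in \msH(\Unit,X)$, $b'\in \msH(\Unit,Y)$ and $Z\in \Irr(\mcC)$, we put
\[
\varepsilon_{b',b}(Z) = \sup\{|\langle b',\Theta_u(b)\rangle| \mid u\in \mcC(Z\otimes X,Y\otimes Z),\ \|u\|\leq 1\}.
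\]

\begin{Prop}\label{PropDecay}
If $\msH$ has no non-zero invariant vectors, then each function $\varepsilon_{b',b}$ vanishes at infinity.
\end{Prop}
\begin{proof}
By \eqref{EqThetaCoef}, and by decomposing $X$ and $Y$ into irreducibles, we may assume that $b=b_i$ and $b'=b_j$. By \eqref{EqHalfBr} and Lemma \ref{LemExp} we have $\langle b_j,\Theta_u(b_i)\rangle = d(Z)^{-1}\Tr((c_Z^{ji})^*u)$. So
\begin{equation}\label{EqEpsHS}
\varepsilon_{b_j,b_i}(Z)^2\leq d(V_i)\, d(Z)^{-1}\Tr((c_Z^{ji})^*c_Z^{ji}).
\end{equation}

Let $\msK(X,Y)$ be the Hilbert space of all $t\in \Hom(\sfH\otimes X,\sfH\otimes Y)$ with $\Tr(t^*t)<\infty$. We use the obvious composition and right tensoring, and we define left tensoring by
\[
t\mapsto (c_Z\otimes 1)(1_Z\otimes t)(c_Z^*\otimes 1).
\]
The adjoint of this map is $t\mapsto (\Tr_Z\otimes \id)((c_Z^*\otimes 1)t(c_Z\otimes 1))$. It agrees with the partial trace \eqref{EqPartTr} in $\msK$, since $(c_{\bar Z}^*\otimes 1)(1\otimes R_Z) = (1\otimes c_Z)(R_Z\otimes 1)$. Hence $\msK$ is a unitary representation.

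Assume that $t\in \msK(\Unit,\Unit)$ is non-zero and invariant. Then $t^*t$ commutes with $c$, and it has a non-zero spectral projection of finite trace. The range of this projection is an object of $\mcC$ to which $c$ restricts. By Lemma \ref{LemFinHalf} and \eqref{EqHalfBr}, this gives a non-zero invariant vector in $\msH$, a contradiction. So $\msK$ has no non-zero invariant vectors.

Let now $p\in \msK(\Unit,\Unit)$ be the projection of $\sfH$ onto the summands with index $i$ or $j$, and put
\[
\phi(Z) = \langle p,\vartheta_Zp\rangle = d(Z)^{-1}\sum_{k,l\in \{i,j\}}\Tr((c_Z^{kl})^*c_Z^{kl}).
\]
By Theorem \ref{TheoKnown}, $\phi$ has a limit $\ell$ at infinity. We have $\langle p,\vartheta_W^np\rangle = \sum_Z \mu_n(Z)\phi(Z)$ for the probability measures
\[
\mu_n(Z) = \frac{d(Z)\dim \mcC(Z,W^{\otimes n})}{d(W)^n}\leq d(Z)\left(\frac{\dim H_W}{d(W)}\right)^n.
\]
These tend to zero pointwise, so $\langle p,\vartheta_W^np\rangle\to \ell$. On the other hand, $\vartheta_W$ is a self-adjoint contraction without fixed vectors, and $-1$ is not in its spectrum since $W$ contains $\Unit$. So $\vartheta_W^n\to 0$ strongly, and $\ell=0$. The proposition now follows from \eqref{EqEpsHS}.
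\end{proof}

\section{Harmonic families}\label{SecHarm}

\subsection{The Poisson boundary}

\begin{Def}
Let $\msH$ be a unitary representation of $\mcC$. A \emph{harmonic family} from $X$ to $Y$ is a family of vectors $\xi_V\in \msH(V\otimes X,V\otimes Y)$, indexed by $V\in \mcC$, such that
\[
(s\otimes 1)\xi_V = \xi_{V'}(s\otimes 1)\quad \textrm{for all } s\in \mcC(V,V'),\qquad (\tr_W\otimes \id)\xi_{W\otimes V} = \xi_V,
\]
and such that $\|\xi\|^2 := \sup_V d(V)^{-1}\|\xi_V\|^2$ is finite. We call $\xi$ \emph{constant} if $\xi_V = 1_V\otimes \xi_{\Unit}$ for all $V$.

We write $\mcP_{\msH}(X,Y)$ for the space of harmonic families, and simply $\mcP(X,Y)$ if $\msH$ is trivial.
\end{Def}

For the trivial representation, \eqref{EqNormTr} shows that $\|\xi\|<\infty$ if and only if the $\xi_V$ are bounded in operator norm. So the $\mcP(X,Y)$ are the morphism spaces of the \emph{Poisson boundary} of Neshveyev and Yamashita \cite{NY17}. This is a tensor C$^*$-category which contains $\mcC$ as the constant families. Its structure is given by
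\begin{equation}\label{EqPoisStruct}
(1_Z\otimes s)_V = s_{V\otimes Z},\qquad (s\otimes 1_Z)_V = s_V\otimes 1_Z,\qquad (s\cdot t)_V = \lim_n\, (\tr_{W^{\otimes n}}\otimes \id)(s_{W^{\otimes n}\otimes V}\,t_{W^{\otimes n}\otimes V}).
\end{equation}
In particular, composition with constant families is pointwise. The same definitions make sense for any unitary tensor C$^*$-category with a chosen non-zero object $W$.

We need the following two results. The first is part of \cite[Theorem 5.7]{NY17}. The second is the theorem of Tomatsu \cite{Tom07}, in the categorical form given in \cite{NY16b}.

\begin{Theorem}\label{TheoPois}
\begin{enumerate}
\item If the Poisson boundary of a unitary tensor C$^*$-category $\mcD$ has only constant morphisms, then $\mcD$ is amenable: the fusion matrix of each object $X$ has norm $d(X)$ on $\ell^2(\Irr(\mcD))$.
\item The inclusion of $\mcC$ into its Poisson boundary is unitarily monoidally equivalent to the restriction functor $\Rep K_q\to \Rep T$.
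\end{enumerate}
\end{Theorem}

We hence identify $\mcP(\Unit,X)$ with the zero weight space of $H_X$. The constant families then correspond to the $K_q$-fixed vectors. In particular $\mcP(\Unit,\Unit) = \C$, which says that the bounded harmonic functions on $\Irr(\mcC)$ are constant.

For $u\in \mcC(Z\otimes X,Y\otimes Z)$, we define the \emph{translate} of $\xi\in \mcP_{\msH}(\Unit,X)$ by
\[
\Theta_u(\xi)_V = (\id\otimes \tr_Z)\big((1_V\otimes u)\xi_{V\otimes Z}\big).
\]
Left and right partial traces commute, so $\Theta_u(\xi)\in \mcP_{\msH}(\Unit,Y)$. Moreover $\|\Theta_u(\xi)\|\leq \|u\|\|\xi\|$.

By \eqref{EqPoisStruct}, the translate of $x\in \mcP(\Unit,X)$ is given by the formula \eqref{EqTheta} evaluated in $\Rep T$. That is,
\begin{equation}\label{EqThetaT}
\Theta_u(x) = (\id\otimes \varphi_Z)\big(u(\,\cdot\,\otimes x)\big),\qquad \textrm{where }\ \varphi_Z(t) = d(Z)^{-1}\bar R_Z^*(t\otimes 1)\bar R_Z\ \textrm{ for }t\in B(H_Z).
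\end{equation}
Here $u(\,\cdot\,\otimes x)$ is viewed as an element of $H_Y\otimes B(H_Z)$. The state $\varphi_Z$ has a density which is diagonal in any orthonormal weight basis. Since $U_{Z,13}^*\bar R_Z = U_{\bar Z,23}\bar R_Z$, it satisfies
\begin{equation}\label{EqInvState}
(\varphi_Z\otimes \id)(U_Z(t\otimes 1)U_Z^*) = \varphi_Z(t)1.
\end{equation}

\subsection{Translates in the absence of invariant vectors}

\begin{Lem}\label{LemHarmExp}
Let $\xi\in \mcP_{\msH}(\Unit,X)$, and write $\xi_V = \sum_i s_{i,V}(1_V\otimes b_i)$ as in Lemma \ref{LemExp}. Then $s_i\in \mcP(V_i,X)$ for all $i$, and the expansion converges in the norm of $\mcP_{\msH}(\Unit,X)$.
\end{Lem}
\begin{proof}
By uniqueness of the expansion, each $s_i$ is natural and harmonic, and $\|s_i\|\leq \|\xi\|$.

For any harmonic family $\eta$, put $g(V) = d(V)^{-1}\|\eta_V\|^2$. By naturality, $g(V)$ is the average of $g$ over the irreducible components of $V$, weighted by dimension. By harmonicity, $g(V)\leq g(W\otimes V)$. So $g(W^{\otimes n}\otimes V)$ increases to a bounded harmonic function of $V$, which has to be constant. It follows that
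\[
\|\eta\|^2 = \lim_n g(W^{\otimes n}),
\]
and that this limit is increasing. By Lemma \ref{LemExp} and monotone convergence we get $\|\xi\|^2 = \sum_i\|s_i\|^2$. The same computation, applied to the difference between $\xi$ and a finite partial sum, shows that the expansion converges in norm.
\end{proof}

\begin{Prop}\label{PropMix}
Assume that $\msH$ has no non-zero invariant vectors, and let $\xi\in \mcP_{\msH}(\Unit,X)$. Let $Z_n\to \infty$ in $\Irr(\mcC)$, and let $u_n\in \mcC(Z_n\otimes X,Y\otimes Z_n)$ be bounded in norm. Then $\Theta_{u_n}(\xi)_V\to 0$ weakly for each $V$.
\end{Prop}
\begin{proof}
The $\Theta_{u_n}$ are uniformly bounded. By Lemma \ref{LemHarmExp}, we may hence assume that $\xi_V = s_V(1_V\otimes b)$ for some $b\in \msH(\Unit,A)$ and $s\in \mcP(A,X)$. Fix $V$, and put
\[
w_n = \big(1_{\bar V}\otimes (1_V\otimes u_n)s_{V\otimes Z_n}\big)(R_V\otimes 1_{Z_n\otimes A})\in \mcC(Z_n\otimes A,\bar V\otimes V\otimes Y\otimes Z_n).
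\]
The $w_n$ are bounded, as $s$ is bounded in operator norm. Further
\[
(1_{\bar V}\otimes \Theta_{u_n}(\xi)_V)R_V = \Theta_{w_n}(b).
\]
The right hand side tends weakly to zero by Proposition \ref{PropDecay}, and $\eta\mapsto (1_{\bar V}\otimes \eta)R_V$ is an isomorphism of Hilbert spaces.
\end{proof}

\subsection{Translates along a wall}

On the Poisson boundary itself, translates behave in the opposite way. Apart from property (T), this is the only place where we use the assumption on the rank.

\begin{Prop}\label{PropWall}
Let $X\neq \Unit$ be irreducible, and let $0\neq x\in \mcP(\Unit,X)$. Then there exist an irreducible $Y\neq \Unit$, a sequence $Z_n\to \infty$ in $\Irr(\mcC)$ and a bounded sequence $u_n\in \mcC(Z_n\otimes X,Y\otimes Z_n)$ such that $\Theta_{u_n}(x)$ converges to a non-zero element of $\mcP(\Unit,Y)$.
\end{Prop}

We first fix some notation. As $x$ has weight zero, it is not a highest weight vector. So there is a simple root $\alpha$ for which $\xi = E_{\alpha}x$ is non-zero.

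One of the two standard braidings on $\mcC$ has the form
\[
\sigma = \mathrm{flip}\circ q^{-(\wt,\wt)}(1+N),
\]
where $N$ is a sum of terms which strictly raise weights in one leg and strictly lower them in the other, always in the same order. Since the rank is at least two, we can pick a non-zero element $\omega$ of the root lattice with
\[
(\omega,\alpha)=0,
\]
which is dominant if the second leg of $N$ lowers weights, and antidominant otherwise.

Let $Z$ be the irreducible object with extreme weight $\omega$. Let $(v_j)_j$ be an orthonormal weight basis of $H_Z$ in which $v=v_0$ has weight $\omega$. By our choice, the first leg of $N$ annihilates $v$, and the range of the second leg is orthogonal to $v$. We put
\[
a = u_{v,v},\qquad a_j = u_{v,v_j}\quad (j\neq 0),\qquad f = u_{x,\xi}^*.
\]

\begin{Lem}\label{LemConv}
The sequences $a^na^{*n}$ and $a^nfa^{*n}$ converge in norm to elements $P$ and $f_{\infty}$ of $C(K_q)$. There is a state $\nu_0$ on $C(K_q)$ with $\nu_0(P)=1$ and $\nu_0(f_{\infty})\neq 0$.
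\end{Lem}
\begin{proof}
For any object $X'$ and weight vector $x'\in H_{X'}$, we have $\langle v\otimes x'|\sigma = q^{-(\omega,\wt x')}\langle x'\otimes v|$ on $H_{X'}\otimes H_Z$. We compare matrix entries in the identity $\sigma U_{X'\otimes Z} = U_{Z\otimes X'}\sigma$.

Take first $X'=Z$, the row $v\otimes v$ and the column $v\otimes v_j$. Since $\sigma(v\otimes v_j) = q^{-(\omega,\wt v_j)}v_j\otimes v$, we find
\[
aa_j = q^{(\omega,\omega-\wt v_j)}a_ja.
\]
The weights of $Z$ have length at most that of $\omega$, and $\omega$ has multiplicity one. So the exponent is strictly positive, and there is $\kappa<1$ with
\begin{equation}\label{EqContr}
\|a^na_j\|\leq \kappa^n\qquad \textrm{for all } j\neq 0 \textrm{ and all } n.
\end{equation}

Take next $X'=X$, the row $v\otimes x$ and the column $\xi\otimes v$. The weights of $x$ and $\xi$ are orthogonal to $\omega$, so $\sigma(\xi\otimes v) = v\otimes \xi+\sum_{j\neq 0}v_j\otimes \xi_j$ for certain $\xi_j\in H_X$. With $g = u_{x,\xi} = f^*$ and $g_j = u_{x,\xi_j}$, we obtain
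\[
ga = ag+\sum_{j\neq 0}a_jg_j.
\]
Unitarity of $U_Z$ gives $1-aa^* = \sum_{j\neq 0}a_ja_j^*$. Hence
\[
a^n(aga^*-g)a^{*n} = -\sum_{j\neq 0}a^nga_j(a^na_j)^*-\sum_{j\neq 0}(a^na_j)g_ja^{*(n+1)}.
\]
By \eqref{EqContr} this is $O(\kappa^n)$, and so is $a^n(aa^*-1)a^{*n}$. This proves the convergence of both sequences.

Let $\pi_{\alpha}: C(K_q)\to C(SU_{q_{\alpha}}(2))$ be the restriction map associated to $\alpha$. The vector $v$ is extreme and its weight is orthogonal to $\alpha$, so it is fixed by $SU_{q_{\alpha}}(2)$. Thus $\pi_{\alpha}(a)=1$, which gives $\pi_{\alpha}(P)=1$ and $\pi_{\alpha}(f_{\infty}) = \pi_{\alpha}(f)$. Finally $\pi_{\alpha}(g)\neq 0$, as the value of $g$ at $E_{\alpha}^*$ is $\|\xi\|^2$. We can hence take for $\nu_0$ a suitable state which factors through $\pi_{\alpha}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropWall}]
Let $Z_n\subseteq Z^{\otimes n}$ be the irreducible subobject generated by $v^{\otimes n}$, and let $p_n\in B(H_{Z_n})$ be the projection onto this vector. The corresponding diagonal coefficient of $U_{Z_n}$ is $a^n$.

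Put $\gamma_n = \varphi_{Z_n}(p_n)$. The operator $(\id\otimes h)(U_{Z_n}(p_n\otimes 1)U_{Z_n}^*)$ is an intertwiner, so it is a scalar, and by \eqref{EqInvState} this scalar is $\gamma_n$. Taking its diagonal entry at $v^{\otimes n}$, we find
\[
\gamma_n = h(a^na^{*n})\to h(P).
\]
We have $h(P)>0$, since $P$ is positive and non-zero and $h$ is faithful.

Consider the completely positive maps
\[
\Psi_n: C(K_q)\to C(K_q),\qquad \Psi_n(k) = \gamma_n^{-1}(\varphi_{Z_n}\otimes \id)\big(U_{Z_n}(p_n\otimes k)U_{Z_n}^*\big).
\]
They are unital by \eqref{EqInvState}. As the density of $\varphi_{Z_n}$ is diagonal, we can write
\[
\Psi_n(k) = a^nka^{*n}+\Xi_n(k),
\]
where $\Xi_n$ is completely positive with $\Xi_n(1) = 1-a^na^{*n}$.

Pass to a subsequence along which $\Psi_n(f)$ converges $\sigma$-weakly to some $k_{\infty}\in L^{\infty}(K_q)$. For each normal state $\nu$ we then have
\[
|\nu(k_{\infty})-\nu(f_{\infty})|\leq \|f\|(1-\nu(P)).
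\]
Suppose that $k_{\infty}=0$. The restrictions of normal states are weak$^*$-dense in the state space of $C(K_q)$, so $|\nu(f_{\infty})|\leq \|f\|(1-\nu(P))$ would hold for all states $\nu$. This fails for $\nu_0$. Hence $k_{\infty}\neq 0$.

Under right translation by $T$, the element $\Psi_n(f)$ transforms by the same non-trivial character as $f$. So $h(\Psi_n(f))=0$, and $h(k_{\infty})=0$. There hence exist an irreducible $Y\neq \Unit$ and $\eta\in H_Y$ such that
\[
y_0 := (\id\otimes h)(U_Y(\eta\otimes k_{\infty}))\neq 0.
\]
Define $t_n: H_{Z_n}\otimes H_X\to H_Y\otimes H_{Z_n}$ by $t_n(z\otimes e) = \langle \xi,e\rangle\, \eta\otimes p_nz$, and put
\[
u_n = (\id\otimes h)\big(U_{Y\otimes Z_n}(t_n\otimes 1)U_{Z_n\otimes X}^*\big).
\]
Then $u_n\in \mcC(Z_n\otimes X,Y\otimes Z_n)$ and $\|u_n\|\leq \|\xi\|\|\eta\|$. Since $(\langle \xi|\otimes 1)U_X^*(|x\rangle\otimes 1) = f$, formula \eqref{EqThetaT} gives
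\[
\Theta_{u_n}(x) = \gamma_n(\id\otimes h)\big(U_Y(\eta\otimes \Psi_n(f))\big)\to h(P)y_0\neq 0. \qedhere
\]
\end{proof}

\begin{Cor}\label{CorFactor}
Let $\msH$ be the direct sum of the trivial representation and a representation without non-zero invariant vectors, and let $E$ be the projection onto the first summand. Let $X\neq \Unit$ be irreducible, and let $\xi\in \mcP_{\msH}(\Unit,X)$ with $E\xi\neq 0$.

Then there exist $Y$, $Z_n$ and $u_n$ as in Proposition \ref{PropWall}, and $0\neq y\in \mcP(\Unit,Y)$, such that $\Theta_{u_n}(\xi)_V\to y_V$ weakly for each $V$.
\end{Cor}
\begin{proof}
Apply Proposition \ref{PropWall} to $E\xi$, and Proposition \ref{PropMix} to $\xi-E\xi$.
\end{proof}

\subsection{Faithfulness of the boundary}

A non-central element of a lattice moves any non-trivial flag manifold. The next proposition is our substitute for this fact.

\begin{Def}
Let $b\in \msH(\Unit,A)$ and $y\in \mcP(\Unit,Y)$. We say that $b$ \emph{fixes} $y$ if
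\begin{equation}\label{EqFix}
y_{V\otimes A}(1_V\otimes b) = (1_V\otimes b\otimes 1_Y)y_V\qquad \textrm{for all }V\in \mcC.
\end{equation}
\end{Def}

\begin{Prop}\label{PropFaithful}
Assume that $\msH$ has no non-zero invariant vectors, and let $Y\neq \Unit$ be irreducible. If $b\in \msH(\Unit,A)$ fixes a non-zero $y\in \mcP(\Unit,Y)$, then $b=0$.
\end{Prop}
\begin{proof}
Assume that $b$ fixes $y$ and $y'$. Then \eqref{EqFix} also holds for the pointwise composite $(y_V\otimes 1)y_V'$. The relation \eqref{EqFix} is preserved by left partial traces and by pointwise limits. So by \eqref{EqPoisStruct}, $b$ fixes $y\otimes y'$. It also fixes the image of $y$ under any morphism of $\mcC$.

Let $e\in H_Y$ be a highest weight vector, let $Y_n\subseteq Y^{\otimes n}$ be generated by $e^{\otimes n}$, and let $y_n$ be the component of $y^{\otimes n}$ in $Y_n$. Then $b$ fixes $y_n$. Moreover $y_n\neq 0$, because $u_{e^{\otimes n},y_n} = (u_{e,y})^n$ and $\mcO(K_q)$ has no zero divisors.

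Fix $n$, put $Z = \bar Y_n$, and consider the morphisms
\[
z_V = (1_V\otimes \bar R_{Y_n}^*)(y_{n,V}\otimes 1_Z)\in \mcC(V\otimes Z,V).
\]
Then \eqref{EqFix} becomes
\begin{equation}\label{EqFixZ}
z_{V\otimes A}(1_V\otimes b\otimes 1_Z) = (1_V\otimes b)z_V = (z_V\otimes 1_A)(1_{V\otimes Z}\otimes b).
\end{equation}
Put $m_V = d(V)^{-1}\Tr(z_V^*z_V)$ and $m = \sup_V m_V$, so that $0<m<\infty$. The middle term of \eqref{EqFixZ} has squared norm $d(V)m_V\|b\|^2$. Computing this instead as the inner product of the two outer terms, and using \eqref{EqThetaCoef}, we get
\[
m_V\|b\|^2 = \langle b,\Theta_u(b)\rangle,\qquad u = d(Z)(\tr_V\otimes \id)\big(z_{V\otimes A}^*(z_V\otimes 1_A)\big)\in \mcC(Z\otimes A,A\otimes Z).
\]
The endomorphism $(\tr_V\otimes \id)(z_V^*z_V)$ of $Z$ is the scalar $m_V/d(Z)$. The endomorphism $(\tr_V\otimes \id)(z_{V\otimes A}^*z_{V\otimes A})$ of $A\otimes Z$ has trace $d(A)m_{V\otimes A}$, so by \eqref{EqNormTr} its norm is at most $d(A)^2m/d(Z)$. The Cauchy--Schwarz inequality for the partial trace now gives $\|u\|\leq d(A)m$. Taking the supremum over $V$, we conclude that
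\[
\|b\|^2\leq d(A)\,\varepsilon_{b,b}(\bar Y_n).
\]
By Proposition \ref{PropDecay}, the right hand side tends to zero as $n\to \infty$.
\end{proof}

\section{The normal subgroup theorem and character rigidity}

\subsection{Dimension-preserving functors}

\begin{Theorem}\label{TheoNST}
Let $K$ be a compact connected Lie group whose Lie algebra is simple and of rank at least two, and let $0<q<1$. Let $F: \Rep K_q\to \mcD$ be a dominant dimension-preserving unitary tensor functor into a unitary tensor C$^*$-category.

Then either $F$ is an equivalence, or $\mcD$ has only finitely many isomorphism classes of irreducible objects.
\end{Theorem}
\begin{proof}
Assume first that $K$ has trivial center, and write $\mcC = \Rep K_q$. We suppose that $\Irr(\mcD)$ is infinite, and we suppress $F$ from the notation for objects.

We claim that $\mcD$ is not amenable. The regular half-braiding of \cite{NY16a} gives a unitary representation $\msH$ of $\mcD$ with $\msH(\Unit,\Unit) = \ell^2(\Irr(\mcD))$, on which $d(W)\vartheta_W$ is the fusion matrix of $W$. Restrict $\msH$ to $\mcC$. If $\mcD$ were amenable, then $1$ would lie in the spectrum of $\vartheta_W$. By \eqref{EqAlmInv} and Theorem \ref{TheoKnown}, the operator $\vartheta_W$ would then have a non-zero fixed vector. As $W$ generates $\mcD$, such a vector is proportional to $(d(S))_{S\in \Irr(\mcD)}$, which is not square summable. This proves the claim.

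Let $\msN(X)\subseteq \mcP_{\msH_F}(\Unit,X)$ be the space of harmonic families $\eta$ which are natural for all morphisms of $\mcD$, that is,
\begin{equation}\label{EqDNat}
\eta_{V'}s = (s\otimes 1_X)\eta_V\qquad \textrm{for all }V,V'\in \mcC\textrm{ and }s\in \mcD(V,V').
\end{equation}
By Theorem \ref{TheoPois}, Frobenius reciprocity and dominance, some $\msN(X')$ contains a non-constant family $\eta$.

Let $E$ be the projection of $\msH_F$ onto the trivial representation. In the expansion $\eta_V = \sum_i s_{i,V}(1_V\otimes b_i)$ of Lemma \ref{LemHarmExp}, some $s_i$ is non-constant. Since $E(b_jb_i^*) = \delta_{ij}1$, we have $s_{i,V} = E(\eta_V(1_V\otimes b_i^*))$. So the family
\[
V\mapsto \big(\eta_V(1_V\otimes b_i^*)\otimes 1_{\bar V_i}\big)(1_V\otimes \bar R_{V_i})
\]
lies in $\msN(X'\otimes \bar V_i)$, and its image under $E$ is non-constant. Decompose $X'\otimes \bar V_i$ into irreducibles of $\mcC$. As $\mcP(\Unit,\Unit) = \C$, we obtain an irreducible $X\neq \Unit$ and $\xi\in \msN(X)$ with $E\xi\neq 0$.

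Condition \eqref{EqDNat} is preserved by the $\Theta_u$ and by pointwise limits. Corollary \ref{CorFactor} therefore gives an irreducible $Y\neq \Unit$ and a non-zero $y\in \mcP(\Unit,Y)$ which satisfies \eqref{EqDNat}.

Let now $A\neq \Unit$ be irreducible in $\mcC$, and let $b\in \mcD(\Unit,A) = \msH_F^{\circ}(\Unit,A)$. Taking $s = 1_V\otimes b$ in \eqref{EqDNat} shows that $b$ fixes $y$. By Proposition \ref{PropFaithful}, $b=0$. By Frobenius reciprocity $F$ is fully faithful, and being dominant it is an equivalence.

For general $K$, let $\mcC_0\subseteq \Rep K_q$ be the representation category of the adjoint group. Let $\mcD_0\subseteq \mcD$ consist of the subobjects of objects in $F(\mcC_0)$, and apply the above to $\mcC_0\to \mcD_0$.

There is an object $X$ such that every irreducible of $\Rep K_q$ is contained in $X\otimes X_0$ for some $X_0\in \mcC_0$. So if $\Irr(\mcD_0)$ is finite, then $\Irr(\mcD)$ is finite. Otherwise $F$ is fully faithful on $\mcC_0$. For $A\neq \Unit$ irreducible we have $A\otimes \bar A\in \mcC_0$, so $FA$ is irreducible. As $d(FA)>1$, we get $\mcD(\Unit,FA)=0$, and $F$ is again an equivalence.
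\end{proof}

\begin{Rem}
None of the hypotheses can be omitted. In rank one, a counterexample is the restriction functor $\Rep O_N^+\to \Rep O_N$ for $N\geq 3$, on the part generated by the even tensor powers of the fundamental representation. For $q=1$, one can restrict to any infinite proper closed subgroup. For $q<1$, restriction to $T$ is a counterexample which does not preserve dimensions. We will see in Section \ref{SecHS} that the finite alternative does occur.
\end{Rem}

\begin{Rem}
In the language of \cite{DCT15,DCK22}, the functor $F$ realizes $\Rep K_q$ by a partial compact quantum group over the set $\Irr(\mcD)$, which contains the canonical partial compact quantum group of $\mcD$. The theorem says that this inclusion can only be proper when the object set is finite.
\end{Rem}

\begin{Cor}\label{CorSimple}
Let $K$ and $q$ be as in Theorem \ref{TheoNST}, and assume that some quantum dimension of $K_q$ is not a cyclotomic integer. This holds for all transcendental $q$. Then every dimension-preserving unitary tensor functor from $\Rep K_q$ to a unitary tensor C$^*$-category is fully faithful.
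\end{Cor}
\begin{proof}
Apply the theorem to the subcategory generated by the image, and use that dimensions in a fusion category are cyclotomic integers \cite[Section 8]{ENO05}.
\end{proof}

For $X\neq \Unit$ irreducible, let $P^X$ be the subfactor planar algebra with box spaces $\End(X\otimes \bar X\otimes X\otimes \cdots)$.

\begin{Cor}
Let $K$ and $q$ be as in Theorem \ref{TheoNST}. Any subfactor planar algebra which contains $P^X$ as a proper planar $*$-subalgebra has finite depth.
\end{Cor}
\begin{proof}
The object $X\otimes \bar X$ generates the representation category of the adjoint group. The inclusion gives a dominant unitary tensor functor $F$ from this category to the even part of the larger planar algebra. It preserves the dimension of $X\otimes \bar X$, which is the index of both planar algebras. A unitary tensor functor cannot increase dimensions, so by additivity $F$ preserves the dimension of each subobject of each power of $X\otimes \bar X$. If $F$ is an equivalence, the two planar algebras are equal.
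\end{proof}

\subsection{Character rigidity}

Let again $K$, $q$ and $\mcC$ be as in Section \ref{SecKq}. Let $\G$ be a compact quantum group of Kac type such that $\Rep \G$ is unitarily monoidally equivalent to $\mcC$. It corresponds to a dimension-preserving fiber functor $F$ from $\mcC$ to finite-dimensional Hilbert spaces, which we take to be strict.

From now on, $U_X = (u_{ij})\in B(FX)\otimes \mcO(\G)$ denotes the corepresentation of $\G$ on $FX$. The partial traces are the usual ones. Since $\G$ is of Kac type, we have in addition to unitarity that
\begin{equation}\label{EqKac}
\sum_j u_{kj}^*u_{ij} = \delta_{ki},\qquad \sum_i u_{ij}u_{il}^* = \delta_{jl}.
\end{equation}

Let $(M,\tau)$ be a finite factor which is generated by the image of a unital $*$-homomorphism $\pi: \mcO(\G)\to M$. We omit $\pi$ from the formulas.

\begin{Lem}\label{LemBimod}
Let $\mathcal{K}$ be a Hilbert $M$-bimodule. Then the spaces $\msH_{\mathcal{K}}(X,Y) = B(FX,FY)\otimes \mathcal{K}$, with the Hilbert--Schmidt inner product on the first factor, form a unitary representation of $\mcC$. Composition and right tensoring are the obvious ones, and left tensoring is given by
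\[
\xi\mapsto U_Z(1\otimes \xi)U_Z^*.
\]
The invariant vectors are the central vectors of $\mathcal{K}$.
\end{Lem}
\begin{proof}
The algebraic identities follow from the naturality and multiplicativity of $U_Z$. The adjoint of left tensoring is the ordinary partial trace of $U_Z^*\eta U_Z$ over $FZ$. This agrees with \eqref{EqPartTr}, as $U_{\bar Z}^*R_Z = U_ZR_Z$. A vector is invariant if and only if it commutes with all $u_{ij}$, and these generate $M$.
\end{proof}

Put $L = L^2(M)$ and $\msH = \msH_L$. Then $\msH$ contains the trivial representation through $s\mapsto Fs\otimes 1$, and we write $E$ for the projection onto it. As $M$ is a factor, the complement has no non-zero invariant vectors.

Write $\rho(m)\in B(L)$ for right multiplication by $m\in M$. With $u_{ij}$ the entries of $U_W$, acting by left multiplication, we put
\[
\Phi: B(L)\to B(L),\qquad \Phi(S) = d(W)^{-1}\sum_{i,j}u_{ij}^*Su_{ij},\qquad \Har = \{S\in B(L)\mid \Phi(S) = S\}.
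\]
The space $\Har$ is a self-adjoint, weakly closed $\rho(M)$-bimodule which contains $\rho(M)$. A cluster point of the Ces\`aro means of $\Phi$ is a unital, completely positive, $\rho(M)$-bimodular projection $\mathcal{E}: B(L)\to \Har$.

For $S\in B(L)$, let $S(U_V)\in B(FV)\otimes L$ be obtained by applying $S$ to each entry of $U_V$, and put
\[
\xi_V^S = S(U_V)U_V^*\in \msH(V,V).
\]
This family is natural, and $\|\xi_V^S\|^2\leq d(V)\|S\|^2$. Its left partial trace is
\[
(\tr_W\otimes \id)\xi_{W\otimes V}^S = (\tr_{FW}\otimes \id)\big(U_W^*S(U_WU_V)\big)U_V^* = \xi_V^{\Phi(S)}.
\]
So for $S = \sum_e e\otimes S_e\in FX\otimes \Har$, with $e$ running through an orthonormal basis of $FX$, we obtain a harmonic family $\xi^S\in \mcP_{\msH}(\Unit,X)$ with components $\xi^{S_e}$. We also write $S^{\dagger} = \sum_e \bar e\otimes S_e^*\in F\bar X\otimes \Har$.

\begin{Lem}\label{LemOpTrans}
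For $u\in \mcC(Z\otimes X,Y\otimes Z)$ and $S\in FX\otimes \Har$, there exist $\Theta_u(S)\in FY\otimes \Har$ and $u^{\dagger}\in \mcC(Z\otimes \bar X,\bar Y\otimes Z)$ with
\[
\xi^{\Theta_u(S)} = \Theta_u(\xi^S),\qquad \Theta_u(S)^{\dagger} = \Theta_{u^{\dagger}}(S^{\dagger}).
\]
Moreover $\|\Theta_u(S)\|\leq C\|u\|\|S\|$ and $\|u^{\dagger}\|\leq C\|u\|$, where $C$ depends only on $X$ and $Y$.
\end{Lem}
\begin{proof}
For $t\in B(FZ)$ and $S_0\in \Har$, and with $u_{ij}$ the entries of $U_Z$, put
\[
\Lambda_t(S_0) = d(Z)^{-1}\sum_{i,j,k}t_{ki}\,\rho(u_{kj})^*S_0\rho(u_{ij})\in \Har.
\]
The matrix $(\rho(u_{kj})^*)_{k,j}$ is unitary, so $\|\Lambda_t(S_0)\|\leq \|t\|\|S_0\|$. Clearly $\Lambda_t(S_0)^* = \Lambda_{t^*}(S_0^*)$.

Write $(Fu)(z\otimes e) = \sum_{e'}e'\otimes u^{e',e}z$ with $u^{e',e}\in B(FZ)$, and define $\Theta_u(S)_{e'} = \sum_e \Lambda_{u^{e',e}}(S_e)$. The first identity then follows from $\xi_{V\otimes Z}^S = S(U_VU_Z)U_Z^*U_V^*$. For the second identity we take
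\[
u^{\dagger} = (1_{\bar Y\otimes Z}\otimes \bar R_X^*)(1_{\bar Y}\otimes u^*\otimes 1_{\bar X})(R_Y\otimes 1_{Z\otimes \bar X}),
\]
whose entries are the operators $(u^{e',e})^*$.
\end{proof}

\begin{Lem}\label{LemAmenCase}
Assume that $E\xi^S=0$ for all irreducible $X\neq \Unit$ and all $S\in FX\otimes \Har$. Then $M$ is finite-dimensional.
\end{Lem}
\begin{proof}
Let $S\in \Har$, and put $f_V = (\id\otimes \tau)(\xi_V^S)\in B(FV)$. Applying the assumption to the elements $e\otimes S$, we see that $f_V$ is orthogonal to the entries of all morphisms $V\to V\otimes X$ with $X\neq \Unit$ irreducible. By Frobenius reciprocity, these entries span the orthogonal complement of $\End(V)$ in $B(FV)$. So $f = E\xi^S$ lies in $\mcP(\Unit,\Unit) = \C$. In terms of the entries of $U_V$, this says that
\[
\sum_j \langle u_{kj},Su_{ij}\rangle = \delta_{ki}\langle 1,S1\rangle,\qquad S\in \Har.
\]
The state $\Omega(S) = \langle 1,\mathcal{E}(S)1\rangle$ on $B(L)$ hence satisfies
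\[
\sum_j \Omega\big(\rho(u_{kj})^*S\rho(u_{ij})\big) = \delta_{ki}\Omega(S),\qquad S\in B(L).
\]
Replace $S$ by $S\rho(u_{il})^*$ and sum over $i$. By \eqref{EqKac} we get $\Omega(\rho(u_{kl})^*S) = \Omega(S\rho(u_{kl})^*)$. As $\Omega$ restricts to the trace on $\rho(M)$, the Cauchy--Schwarz inequality shows that $\Omega$ is $\rho(M)$-central.

By \cite[Theorem 5.1]{Con76}, the coarse bimodule $L\otimes L$ then has almost central unit vectors. By Lemma \ref{LemBimod} and Theorem \ref{TheoKnown}, it has a non-zero central vector. So there is a non-zero Hilbert--Schmidt operator on $L$ which commutes with $M$, and the factor $M$ is finite-dimensional.
\end{proof}

\begin{Theorem}\label{TheoChar}
Let $K$ be a compact connected simple Lie group with trivial center and of rank at least two, and let $0<q<1$. Let $\G$ be a compact quantum group of Kac type which is monoidally equivalent to $K_q$. Let $\pi$ be a unital $*$-homomorphism from $\mcO(\G)$ into a finite factor $(M,\tau)$ such that $\pi(\mcO(\G))'' = M$.

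Then either $M$ is finite-dimensional, or $\tau\circ \pi$ is the Haar state. In the second case, $\pi$ extends to an isomorphism $L^{\infty}(\G)\cong M$.
\end{Theorem}
\begin{proof}
Assume that $M$ is infinite-dimensional. By Lemma \ref{LemAmenCase}, there are an irreducible $X\neq \Unit$ and $S^0\in FX\otimes \Har$ with $E\xi^{S^0}\neq 0$. Let $Y$, $u_n$ and $y$ be given by Corollary \ref{CorFactor}, and let $S\in FY\otimes \Har$ be a weak cluster point of the bounded sequence $\Theta_{u_n}(S^0)$. Then $\xi^S = y$.

By Lemma \ref{LemOpTrans}, $S^{\dagger}$ is a weak cluster point of $\Theta_{u_n^{\dagger}}((S^0)^{\dagger})$, and the $u_n^{\dagger}$ are bounded. So Proposition \ref{PropMix} shows that $\xi^{S^{\dagger}}$ also takes its values in the trivial representation.

Fix a basis vector $e$ of $FY$, and let $y_V^e\in B(FV)$ be the corresponding component of $y_V$. By the above, there are matrices $y_V'\in B(FV)$ such that
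\[
S_e(U_V) = y_V^eU_V,\qquad S_e^*(U_V) = y_V'U_V,\qquad V\in \mcC.
\]
For $A\in \mcC$, put $c_A = (\id\otimes \tau)(U_A)\in B(FA)$. Write $u_{ij}$ and $w_{mn}$ for the entries of $U_V$ and $U_A$. Using the first relation in \eqref{EqKac}, we compute
\begin{align*}
\sum_j \langle u_{kj},S_e(u_{ij}w_{mn})\rangle &= \big(y_{V\otimes A}^e(1\otimes c_A)\big)_{(i,m),(k,n)},\\
\sum_j \langle S_e^*u_{kj},u_{ij}w_{mn}\rangle &= \big((y_V')^*\otimes c_A\big)_{(i,m),(k,n)}.
\end{align*}
The left hand sides are equal. Taking $A=\Unit$ gives $(y_V')^* = y_V^e$, and hence
\[
y_{V\otimes A}^e(1\otimes c_A) = y_V^e\otimes c_A\qquad \textrm{for all }V,A\textrm{ and }e.
\]
This means that each vector $b$ in the range of $c_A$, viewed as an element of $\msH_F(\Unit,A) = FA$, fixes $y$.

If $A\neq \Unit$ is irreducible, then $b\in \msH_F^{\circ}(\Unit,A)$, so $b=0$ by Proposition \ref{PropFaithful}. Thus $c_A=0$ for all irreducible $A\neq \Unit$, which says that $\tau\circ \pi$ is the Haar state. The last statement follows from the uniqueness of the GNS construction.
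\end{proof}

\begin{Cor}\label{CorG}
Let $\G$ be as in Theorem \ref{TheoChar}.
\begin{enumerate}
\item Every proper closed quantum subgroup of $\G$ is finite.
\item The Haar state is the only tracial state on the reduced C$^*$-algebra $C_r(\G)$, and $L^{\infty}(\G)$ is a $\mathrm{II}_1$ factor.
\end{enumerate}
\end{Cor}
\begin{proof}
A closed quantum subgroup is again of Kac type, so the restriction functor is dominant and dimension-preserving. The first part hence follows from Theorem \ref{TheoNST}.

For the second part, an extremal tracial state on $C_r(\G)$ generates a finite factor. By Theorem \ref{TheoChar}, it is enough to rule out finite-dimensional representations of $C_r(\G)$. The tensor product of such a representation with its conjugate contains the counit, and it factors through $C_r(\G)$ by Fell absorption. The character of $W$ would then have norm at least $d(W)$ in $C_r(\G)$. But this norm is the norm of the fusion matrix of $W$, which is at most $\dim H_W<d(W)$.
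\end{proof}

\subsection{The Higman--Sims graph}\label{SecHS}

The Higman--Sims graph is the strongly regular graph with parameters $(100,22,0,6)$. Let $\G_{HS}$ be its quantum automorphism group. The algebra $\mcO(\G_{HS})$ is generated by the entries of a universal magic unitary which commutes with the adjacency matrix. In particular $\G_{HS}$ is of Kac type.

By \cite{Ban05}, the planar algebra of $\G_{HS}$ is the one generated by the adjacency matrix. By the work of Jaeger \cite{Jae92} and Kuperberg \cite{Kup97}, this is the planar algebra of the four-dimensional representation of the $q$-deformation of $Sp(4)$, for the value of $q$ at which this representation has quantum dimension $10$. Passing to even parts, $\G_{HS}$ is monoidally equivalent to the $q$-deformation of $SO(5)$, which has trivial center and rank two.

Restriction from $\G_{HS}$ to the classical automorphism group of the graph therefore realizes the finite alternative of Theorem \ref{TheoNST}. In the other direction, Theorem \ref{TheoChar} and Corollary \ref{CorG} give the following.

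\begin{Cor}
Every proper closed quantum subgroup of $\G_{HS}$ is finite.

If a $\mathrm{II}_1$ factor $M$ is generated by the entries of a magic unitary which commutes with the adjacency matrix of the Higman--Sims graph, then there is an isomorphism $L^{\infty}(\G_{HS})\cong M$ which sends the fundamental magic unitary to the given one.
\end{Cor}

\end{document}
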